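\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dv}{div}

\title[Mean convexity without convexity]{Nonconvex translators and closed ancient solutions\\ with positive mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

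\begin{document}

\begin{abstract}
Spruck and Xiao proved that complete translators in $\R^3$ with positive mean curvature are convex. We show that this fails in $\R^{n+1}$ for every $n\ge3$. In $\R^4$ we determine all nonconvex domains of complete translating graphs: they are the sides of the nonflat properly embedded minimal surfaces of bounded curvature, and for each of them the possible speeds form a closed half-line. We also construct, for every $n\ge3$, a closed embedded ancient mean curvature flow in $\R^{n+1}$ which has positive mean curvature and is not convex. All these solutions emanate from unstable minimal hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of a parabolic equation that have existed for all past time tend to be more convex than their definition requires. For the mean curvature flow
\[
\partial_tX=-H\nu\,,
\]
the basic instance is the theorem of Huisken--Sinestrari \cite{HS99} and White \cite{Whi03} that singularity models of closed mean-convex flows are convex. One would like to know when the condition $H>0$ forces convexity by itself, with no reference to a singularity.

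Here we consider this question for two classes of ancient solutions: translators and closed flows. The graph of a function $u$ on a domain $D\subset\R^n$ translates upward with speed $c>0$ if
\begin{equation}\label{eq:translator}
\dv\Big(\frac{\nabla u}{W}\Big)=\frac cW\,,\qquad W=\sqrt{1+|\nabla u|^2}\,.
\end{equation}
Its mean curvature is then $c/W>0$. Spruck and Xiao \cite{SX20} proved that complete two-sided translators in $\R^3$ with $H>0$ are convex, and the classification of translating graphs in $\R^3$ \cite{HIMW19} rests on their theorem. In higher dimensions convexity has been obtained under additional hypotheses, such as two-convexity \cite{SS21,XY23}. To our knowledge, it was open for $3\le n\le7$ whether $H>0$ suffices. Our first result shows that it does not, so that the Spruck--Xiao theorem holds exactly for $n\le2$.

\begin{alphatheorem}[cf.\ Theorem \ref{thm:existence} and Section \ref{sec:proofA}]\label{thmA}
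For every $n\ge3$ there is a complete, properly embedded translating graph in $\R^{n+1}$ which has principal curvatures of both signs at some point.
\end{alphatheorem}

The domain of a complete translating graph in $\R^3$ is the plane or a strip, and a strip occurs exactly when its width is at least $\pi/c$ \cite{Sha15,SX20,BLT20,HIMW19}. One dimension higher the list is much longer, and we determine its nonconvex part. Below, $\Lambda(\Sigma)$ is the top of the spectrum of the Jacobi operator, and $\kappa(\Sigma)$ is the supremum of the absolute values of the principal curvatures.

\begin{alphatheorem}[cf.\ Section \ref{sec:rigidity}]\label{thmB}
A nonconvex domain $D\subset\R^3$ carries a complete translating graph of some speed if and only if it is one of the two sides of a nonflat, connected, properly embedded minimal surface $\Sigma$ of bounded curvature. In that case every such graph tends to $+\infty$ along $\Sigma$, and the possible speeds form a half-line $[c_*,\infty)$ with
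\[
\max\big\{2\sqrt{\Lambda(\Sigma)},\ \kappa(\Sigma)/C\big\}\le c_*\le3\kappa(\Sigma)\,,
\]
where $C$ is a universal constant. A speed $c$ is possible exactly when $\Sigma\times\R$ minimizes the weighted area $\int e^{cz}$ among compactly supported perturbations inside $\overline D\times\R$.
\end{alphatheorem}

A side of the helicoid thus gives a nonconvex example diffeomorphic to $\R^3$. A side of a triply periodic minimal surface gives one of infinite topology.

Closed ancient solutions with $H>0$ are convex if they are noncollapsed \cite{HK17}, or if they satisfy a pinching condition and a volume growth bound \cite{Lan17}. The nonconvex ancient solutions with $H>0$ constructed in \cite{MP21,CHL25} are noncompact, and the closed ones constructed in \cite{BLM21} are not mean convex. We show that closed examples with $H>0$ exist.

\begin{alphatheorem}[cf.\ Theorem \ref{thm:closed}]\label{thmC}
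For every $n\ge3$ there is a smooth, closed, embedded ancient solution in $\R^{n+1}$ which has $H>0$ and is diffeomorphic to $S^1\times S^{n-1}$. In particular, it is not convex.
\end{alphatheorem}

The idea behind these results is taken from Bourni and Franz \cite[Section 6]{BF26}. They use the first Jacobi eigenfunction of an unstable free boundary minimal hypersurface to produce a mean-convex foliation next to it. They then turn the corresponding exponential mode into barriers for an ancient flow.

For translators the height $z$ takes the place of time. The exponential modes $e^{-az}\varphi$ on $\Sigma\times\R$ satisfy $a^2-ca+\Lambda=0$, which explains the bound $c\ge2\sqrt\Lambda$. We construct the translator by minimization, following the way Hardt and Simon \cite{HaS85} foliate one side of a minimizing cone, with vertical translations in place of dilations. The mean-convex foliation is what prevents the limit from being vertical.

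For Theorem \ref{thmC} we close up the region between the two ends of a catenoid by a rim that comes in from infinity. The difficulty is that the rim disturbs the unstable neck. We show that the neck survives until the rim arrives, because the speed of the rim exceeds $\sqrt\Lambda$.

\subsection{Further literature}

Ancient flows out of unstable minimal hypersurfaces were constructed by Choi--Mantoulidis \cite{CM22} in the closed case, and by Mramor--Payne \cite{MP21} and Choi--Huang--Lee \cite{CHL25} in Euclidean space. The eternal solution that leaves the catenoid in \cite{MP21} and the ancient pancake of \cite{BLT21} are the closest relatives of the solution in Theorem \ref{thmC}. Convex solutions in slabs are studied in \cite{Wan11,BLT22,BLL23}, and general ancient solutions in slabs in \cite{MSS26}. Bamler and Lai \cite{BL26} have classified the asymptotically cylindrical ancient flows.

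Whether \emph{entire} solutions of \eqref{eq:translator} are convex is a Bernstein-type problem going back to Wang \cite{Wan11}. For $n\ge8$, nonconvex entire solutions modelled on the Bombieri--De Giorgi--Giusti graph have been announced by del Pino and collaborators; see \cite{dPKW13} for this circle of questions.

The threshold in Theorem \ref{thmB} is analogous to the minimal speed of a monostable reaction--diffusion front. Characterizing such speeds by an exponentially weighted functional is an idea familiar from that setting \cite{MN08}.

\subsection{Future directions}

Our graphs are not entire, and we do not decide whether a complete translating graph over a convex domain is convex when $3\le n\le7$. Theorem \ref{thmC} uses that the catenoid lies in a slab, so it leaves open the case of closed flows in $\R^3$. It would also be interesting to know for which surfaces $c_*=2\sqrt{\Lambda(\Sigma)}$.

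\subsection{Plan of the paper}

Section \ref{sec:def} fixes the notation. In Section \ref{sec:graphs} we build the mean-convex foliation and study a one-sided minimizing condition. In Section \ref{sec:construction} we construct translators under that condition and prove Theorem \ref{thmA}. Section \ref{sec:rigidity} contains the proof of Theorem \ref{thmB}, and Section \ref{sec:closed} that of Theorem \ref{thmC}.

\section{Definitions and notation}\label{sec:def}

Throughout, $\Sigma$ is a smooth, connected, properly embedded minimal hypersurface of Euclidean space. A \emph{side} $\Omega$ of $\Sigma$ is one of the two components of its complement, and $\eta$ is the unit normal of $\Sigma$ pointing out of $\Omega$. The mean curvature of the boundary of a region is $H=\dv\nu$, where $\nu$ is the outward unit normal.

\subsection{The Jacobi operator}

We write $J=\Delta_\Sigma+|A|^2$ and
\[
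\Lambda(\Sigma)=\sup_{0\ne\varphi\in C^\infty_c(\Sigma)}\frac{\int_\Sigma(|A|^2\varphi^2-|\nabla\varphi|^2)}{\int_\Sigma\varphi^2}\,.
\]
Thus $\Sigma$ is unstable if and only if $\Lambda(\Sigma)>0$. For a small function $w$, let $\Sigma_w=\{p-w(p)\eta(p)\}$, with unit normal $\nu_w$ close to $\eta$. Setting $|w|_2=|w|+|\nabla w|+|\nabla^2w|$, we have the standard pointwise expansions
\begin{equation}\label{eq:expansion}
H_{\Sigma_w}=Jw+O(|w|_2^2)\,,\qquad\langle\nu_w,\eta\rangle=1+O(|w|_2^2)\,.
\end{equation}
The constants depend on bounds for $A$ and $\nabla A$.

\subsection{Translators and weighted area}

Points of $\R^n\times\R$ are denoted by $(x,z)$, and $e_z$ is the vertical unit vector. Translators of speed $c$ are the critical points of
\[
\cA_c(S)=\int_Se^{cz}\,d\mathcal H^n\,,
\]
that is, the minimal hypersurfaces of the metric $e^{2cz/n}\delta$ \cite{Ilm94}. The cylinder $\Sigma\times\R$ over a minimal hypersurface $\Sigma\subset\R^n$ is one of them. On any translator, $\nu_z=\langle\nu,e_z\rangle$ satisfies
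\begin{equation}\label{eq:jacobi}
\Delta z=c\,\nu_z^2\,,\qquad\Delta\nu_z+c\langle e_z,\nabla\nu_z\rangle+|A|^2\nu_z=0\,.
\end{equation}

A \emph{complete translating graph} over a connected open set $D$ is a solution of \eqref{eq:translator} whose graph is a closed subset of $\R^{n+1}$. Equivalently, $|u|\to\infty$ at every point of $\partial D$.

\begin{remark}\label{rem:limit}
Let $M$ be such a graph, and let $x_i\in D$ converge to $\bar x\in\partial D$. Suppose that the translates $M-u(x_i)e_z$, based at $(x_i,0)$, converge smoothly to a complete connected hypersurface $M'$. Each point of $M'$ comes from points of $M$ whose heights diverge, so $M'$ projects into $\partial D$. Since $\partial D$ has empty interior, $M'$ is everywhere vertical. Hence $M'=\Sigma'\times\R$, where $\Sigma'$ is a complete minimal hypersurface with $\bar x\in\Sigma'\subset\partial D$.
\end{remark}

\section{Graphs over a minimal hypersurface}\label{sec:graphs}

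\subsection{A mean-convex foliation}

The following is a localized form of the foliation in \cite{BF26}.

\begin{lemma}\label{lem:foliation}
Let $\Sigma\subset\R^n$ be unstable. There are an open set $U\subset\Sigma$ on which $A\not\equiv0$ and a connected open set $V\subset\Omega$ with the following properties.
\begin{enumerate}
\item $V$ contains a one-sided neighborhood of each point of $U$.
\item No minimal hypersurface that is closed in $\R^n$ and contained in $\Omega$ meets $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth bounded connected domain $U\subset\Sigma$ whose first Dirichlet eigenfunction $\varphi_1>0$ satisfies $J\varphi_1=\lambda\varphi_1$ with $\lambda>0$. Then $A\not\equiv0$ on $U$. Let $\chi\ge0$ be smooth on $\overline U$ and equal to $\operatorname{dist}(\cdot,\partial U)^2$ near $\partial U$. Since $J\chi>0$ on $\partial U$, the function $\varphi=\varphi_1+\delta\chi$ satisfies $J\varphi>0$ on $\overline U$ for small $\delta>0$.

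By \eqref{eq:expansion}, there is $s_0>0$ such that the graphs $\Sigma_{s\varphi}$ over $U$, for $0<s<s_0$, have $H>0$ and foliate an open set $V\subset\Omega$. Their boundaries lie in $\Sigma$, and (1) is clear.

Suppose that a hypersurface $\Sigma'$ as in (2) meets $V$. Since $\Sigma'$ is closed and disjoint from $\Sigma$, there is a smallest $s>0$ for which it meets $\Sigma_{s\varphi}$. The contact point is interior, and there $\Sigma'$ lies on the side toward which the mean curvature vector of $\Sigma_{s\varphi}$ points. This contradicts the maximum principle.
\end{proof}

\subsection{One-sided minimization}

\begin{definition}
The side $\Omega$ is \emph{$c$-minimizing} if every bounded set $F\subset\Omega\times\R$ of finite perimeter satisfies
\begin{equation}\label{eq:min}
\cA_c\big(\partial^*F\cap(\Sigma\times\R)\big)\le\cA_c\big(\partial^*F\cap(\Omega\times\R)\big)\,.
\end{equation}
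\end{definition}

\begin{lemma}\label{lem:min}
Let $c>0$.
\begin{enumerate}
\item Let $\xi$ be a vector field, continuous on $\overline\Omega$ and locally Lipschitz in $\Omega$, with $|\xi|\le1$ and $\xi=\eta$ on $\Sigma$. If $\dv\xi\le c\sqrt{1-|\xi|^2}$, then $\Omega$ is $c$-minimizing.
\item Suppose that $\Sigma$ has an embedded tubular neighborhood of radius $\rho$. Then $\Omega$ is $c$-minimizing for $c\ge3n/\rho$. If $n=3$, this holds for $c\ge3/\rho$.
\item If $\Omega$ is $c$-minimizing, then $c^2\ge4\Lambda(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The field $Y=e^{cz}(-\xi,\sqrt{1-|\xi|^2})$ satisfies $|Y|=e^{cz}$ and $\d v Y\ge0$, and $Y=-e^{cz}\eta$ on $\Sigma\times\R$. The divergence theorem on $F$ gives \eqref{eq:min}.

(2) Scale so that $\rho=1$, and let $d$ be the distance to $\Sigma$ in $\Omega$. Put $\xi=-\cos(2d)\nabla d$ where $d\le\pi/4$, and $\xi=0$ elsewhere. The principal curvatures satisfy $|\kappa_i|\le1$ and $\sum\kappa_i=0$. So, where $d<\pi/4$,
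\[
\dv\xi=2\sin2d-\Delta d\,\cos2d\,,\qquad-\Delta d=\sum_i\frac{\kappa_i^2d}{1-\kappa_id}\le5(n-1)d\,.
\]
Since $2d\cos2d\le\sin2d$, we get $\dv\xi\le3n\sin2d=3n\sqrt{1-|\xi|^2}$. If $n=3$, then $-\Delta d\le2d/(1-d^2)$. The inequality $2d\cot2d\le1-\frac43d^2$ then gives $\dv\xi\le3\sin2d$. In both cases (1) applies.

(3) Apply \eqref{eq:min} to the region between $\Sigma\times\R$ and the normal graph of $s\varphi(p)\chi(z)$, where $\varphi,\chi\ge0$ are Lipschitz with compact support. Letting $s\to0$ gives
\[
\int_\R\int_\Sigma\big(|\nabla\varphi|^2\chi^2+\varphi^2\chi'^2-|A|^2\varphi^2\chi^2\big)e^{cz}\ge0\,.
\]
The infimum of $\int\chi'^2e^{cz}\big/\int\chi^2e^{cz}$ is $c^2/4$, which proves the claim.
\end{proof}

\section{Constructing translators}\label{sec:construction}

\subsection{The existence theorem}

We use the standard regularity and compactness theory of minimizing boundaries \cite[Section 37]{Sim83}. In an ambient manifold of dimension at most $7$ they are smooth, and locally minimizing sequences subconverge smoothly with multiplicity one.

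\begin{theorem}\label{thm:existence}
Let $3\le n\le6$, let $\Sigma\subset\R^n$ be unstable, and suppose that the side $\Omega$ is $c$-minimizing. Let $V$ be as in Lemma \ref{lem:foliation}. Then there is a complete translating graph $M$ of speed $c$ over a domain $D$ with $V\subset D\subset\Omega$. Moreover, a sequence of vertical translates of $M$ converges smoothly to $\Sigma\times\R$, in the pointed sense. In particular, $M$ has principal curvatures of both signs at some point.
\end{theorem}

\begin{proof}
Let $O=(\R^n\setminus\Omega)\times\R$, and let $P(G)=\cA_c(\partial^*G)$ denote weighted perimeter. When we compare sets that agree outside a half-cylinder $B_R\times(-\infty,T)$, we compute $P$ in a slightly larger half-cylinder. The weight is integrable there. Recall that
\begin{equation}\label{eq:submodular}
P(G\cup G')+P(G\cap G')\le P(G)+P(G')\,.
\end{equation}
Fix $x_0\in V$. For $j>|x_0|$ and $L>0$, let $Z_j=B_j\times(-\infty,0)$. We minimize $P$ among the sets $G\supset O$ that coincide with $O\cup\{z<-L\}$ outside $Z_j$. Minimizers exist by the direct method, and by \eqref{eq:submodular} the intersection of two minimizers is again one. Let $G_{j,L}$ be the minimizer of least weighted volume in $Z_j$. It is contained in every other minimizer.

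\smallskip
\emph{Step 1: monotonicity.} Write $G=G_{j,L}$ and let $h>0$. Vertical translation multiplies $P$ by a constant, so $G+he_z$ solves the translated problem. The set $G\cap(G+he_z)$ is admissible for the original problem, and $G\cup(G+he_z)$ is admissible for the translated one. By \eqref{eq:submodular}, the intersection is a minimizer. Hence
\begin{equation}\label{eq:monotone}
G\subset G+he_z\qquad\text{for all }h>0\,.
\end{equation}

\emph{Step 2: regularity.} The hypersurface $\Sigma\times\R$ is smooth and critical for $\cA_c$, so $O$ minimizes $P$ in all sufficiently small balls. The radius can be chosen locally uniformly in $x$ and independently of $z$.

Suppose that a set $G\supset O$ minimizes $P$ in such a ball among sets containing $O$. For an arbitrary competitor $G'$ in that ball,
\[
P(G)\le P(G'\cup O)\le P(G')+P(O)-P(G'\cap O)\le P(G')\,.
\]
So the constraint can be dropped. It follows that $\partial G_{j,L}\cap Z_j$ is a smooth translator. Moreover, the compactness theorem applies to these sets and to their vertical translates. We identify each minimizer with its closed representative.

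\smallskip
\emph{Step 3: the height over $x_0$ is finite.} Let
\[
h_{j,L}=\sup\{z:(x_0,z)\in G_{j,L}\}\le0\,.
\]
Take $f=\frac c2|x|^2-a$, with $a$ so large that $f<-L$ on $\overline B_j$, and put $W_f=\sqrt{1+|\nabla f|^2}$. Then $\dv(\nabla f/W_f)>c/W_f$. Hence the field $Y=e^{cz}(-\nabla f,1)/W_f$ has negative divergence.

Let $F=\{|x|<j,\ z<f(x)\}\setminus G_{j,L}$. Write $\partial^*F=S_1\cup S_2$, where $S_1$ is the part in the graph of $f$. The remaining part $S_2$ lies in $\partial^*G_{j,L}$, and it disappears when $F$ is added to $G_{j,L}$. Therefore
\[
P(G_{j,L}\cup F)-P(G_{j,L})\le\cA_c(S_1)-\cA_c(S_2)\le\int_F\dv Y\,.
\]
By minimality $F$ is a null set, so $h_{j,L}\ge f(x_0)>-\infty$.

\smallskip
\emph{Step 4: for fixed $j$, we have $h_{j,L}\to-\infty$ as $L\to\infty$.} Let $G_\infty$ be a subsequential limit of $G_{j,L}$. It contains $O$ and agrees with $O$ outside $Z_j$. Comparing with $O\cup\{z<-L\}$ and using lower semicontinuity, we get $P(G_\infty)\le P(O)$.

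On the other hand, \eqref{eq:min} extends to sets $F$ contained in any half-cylinder $B_R\times(-\infty,T)$. To see this, apply it to $F\cap\{z>-T'\}$, at a cost of at most $|B_R|e^{-cT'}$, and let $T'\to\infty$. So $O$ minimizes $P$ among its supersets in every half-cylinder, and then so does $G_\infty$.

By Step 2, $\partial G_\infty$ is a smooth translator in all of $\R^{n+1}$. It lies in $\overline\Omega\times\R$ and agrees with $\Sigma\times\R$ outside $\overline Z_j$. By the strong maximum principle, $\Sigma\times\R$ is one of its components. Any other component would lie in $\overline Z_j$ and have a highest point. At that point $\Delta z=c>0$ by \eqref{eq:jacobi}, which is impossible. Hence $G_\infty=O$.

If $h_{j,L}\ge-C$ along the subsequence, then $(x_0,-C-1)\in G_{j,L}$ by \eqref{eq:monotone}. By Step 2 this point would belong to $G_\infty=O$, contradicting $x_0\in\Omega$.

\smallskip
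\emph{Step 5: the limit is a graph.} Choose $L_j$ with $h_j:=h_{j,L_j}\le-j$. The sets $G_{j,L_j}-h_je_z$ are minimizing, in the sense of Step 2, in $B_j\times(-\infty,j)$. Their boundaries contain $(x_0,0)$. A subsequence converges to a set $G\supset O$ which satisfies \eqref{eq:monotone} and minimizes in small balls. Its boundary is a smooth, properly embedded translator.

Let $M$ be the component of $\partial G$ through $(x_0,0)$. By the strong maximum principle, $M\subset\Omega\times\R$. By \eqref{eq:monotone}, we have $\nu_z\ge0$ on $M$. So \eqref{eq:jacobi} gives either $\nu_z\equiv0$ or $\nu_z>0$.

In the first case $M=\Sigma'\times\R$, where $\Sigma'\subset\Omega$ is a minimal hypersurface, closed in $\R^n$, that passes through $x_0\in V$. This is excluded by Lemma \ref{lem:foliation}. So $\nu_z>0$, and by \eqref{eq:monotone} each vertical line meets $M$ at most once. Thus $M$ is a complete translating graph over a domain $D$ with $x_0\in D\subset\Omega$.

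\smallskip
\emph{Step 6: the domain.} Let $\bar x\in\partial D$, and let $x_i\in D$ converge to $\bar x$. By Step 2, the sets $G-u(x_i)e_z$ subconverge smoothly. By Remark \ref{rem:limit}, the component of the limit boundary through $(\bar x,0)$ is a cylinder $\Sigma'\times\R$. Here $\Sigma'\subset\overline\Omega$ is minimal and closed in $\R^n$. By the strong maximum principle, either $\Sigma'=\Sigma$ or $\Sigma'\subset\Omega$. In both cases $\bar x\notin V$, by Lemma \ref{lem:foliation}.

Since $V$ is connected and meets $D$, it follows that $V\subset D$, and hence $U\subset\partial D$. Taking $\bar x\in U$ with $A(\bar x)\ne0$, we obtain $\Sigma'=\Sigma$. The principal curvatures of $\Sigma$ at $\bar x$ have both signs. So the same holds for $M$ at $(x_i,u(x_i))$ for large $i$ in the subsequence.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec:proofA}

The catenoid in $\R^3$ is unstable and has a tubular neighborhood of positive radius. By Lemma \ref{lem:min}(2), its sides are $c$-minimizing for large $c$. Theorem \ref{thm:existence} gives the required translator $M\subset\R^4$. For $n>3$, take $M\times\R^{n-3}$. \qed

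\section{Rigidity of the domains}\label{sec:rigidity}

In this section $n=3$. We use the following results.

\begin{itemize}
\item[(a)] A complete two-sided stable minimal immersion of a hypersurface in $\R^3$ or $\R^4$ is flat \cite{dCP79,FCS80,CL24}.
\item[(b)] A complete embedded minimal surface of bounded curvature in $\R^3$ is properly embedded \cite{Ros01}.
\item[(c)] Two disjoint, connected, properly embedded minimal surfaces in $\R^3$ are parallel planes \cite{HM90}.
\item[(d)] A nonflat, properly embedded minimal surface $\Sigma\subset\R^3$ of bounded curvature has an embedded open tubular neighborhood of radius $1/\kappa(\Sigma)$ \cite{MR08}.
\end{itemize}

\begin{proposition}\label{prop:necessary}
Let $u$ be a complete translating graph of speed $c$ over a nonconvex domain $D\subset\R^3$. Then $D$ is a side of a nonflat, connected, properly embedded minimal surface $\Sigma$ with $\kappa(\Sigma)\le Cc$, where $C$ is universal. Moreover, $u\to+\infty$ along $\Sigma$, and $D$ is $c'$-minimizing for every $c'\ge c$.
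\end{proposition}

\begin{proof}
We first claim that the graph $M$ satisfies $|A|\le Cc$. If no such constant existed, point picking and rescaling would produce a complete, two-sided, nonflat minimal immersion in $\R^4$. By \eqref{eq:jacobi} and the Harnack inequality, suitable multiples of $\nu_z>0$ would converge to a positive Jacobi field on it. It would therefore be stable, contrary to (a).

So Remark \ref{rem:limit} applies, along a subsequence, to every sequence in $D$ converging to a point of $\partial D$. Each point of $\partial D$ thus lies on a complete minimal surface $\Sigma'\subset\partial D$ with $|A|\le Cc$.

The vertical translates of $M$ are embedded and pairwise disjoint. Hence two pieces of such limit surfaces that meet lie locally on one side of each other, and they coincide by the strong maximum principle. The surfaces $\Sigma'$ are therefore embedded, and any two are disjoint or equal. By (b) they are proper. By (c), either they are all parallel planes or there is only one of them.

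If they are parallel planes, then $D$ is a component of the complement of a closed union of parallel planes, and so it is convex. Hence $\partial D$ is a single nonflat surface $\Sigma$, and $D$ is a side of $\Sigma$.

The same limits show that the tangent planes of $M$ converge to those of $\Sigma\times\R$ as $x\to\Sigma$. Since $\Sigma$ is connected, $\nabla u/W$ extends continuously to $\overline D$, with boundary value either $\eta$ everywhere or $-\eta$ everywhere.

In the second case, $\xi=-\nabla u/W$ has $\dv\xi\le0$. By Lemma \ref{lem:min}(1), $D$ is then $c'$-minimizing for every $c'>0$. By Lemma \ref{lem:min}(3), $\Sigma$ is stable, which contradicts (a).

So the boundary value is $\eta$. Then $u$ increases toward $\Sigma$, and $u\to+\infty$ there. Finally, $\xi=\nabla u/W$ satisfies $\dv\xi=c\sqrt{1-|\xi|^2}$, so Lemma \ref{lem:min}(1) applies for every $c'\ge c$.
\end{proof}

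\begin{proof}[Proof of Theorem \ref{thmB}]
Necessity, and the behavior of $u$ along $\Sigma$, are contained in Proposition \ref{prop:necessary}.

Conversely, let $\Omega$ be a side of a nonflat, connected, properly embedded minimal surface $\Sigma$ of bounded curvature. By (a), $\Sigma$ is unstable. Let $I$ be the set of $c>0$ for which $\Omega$ is $c$-minimizing.

For $c\in I$, Theorem \ref{thm:existence} gives a complete translating graph over a domain $D\subset\Omega$ that contains $V$. This domain agrees with $\Omega$ near a nonflat piece of $\Sigma$, so it is not convex. By Proposition \ref{prop:necessary}, $\partial D$ is a connected minimal surface. It contains an open subset of $\Sigma$, so $\partial D=\Sigma$ and $D=\Omega$.

Together with Proposition \ref{prop:necessary}, this shows that $I$ is exactly the set of possible speeds, and that $c\in I$ implies $[c,\infty)\subset I$. For each fixed $F$, the inequality \eqref{eq:min} is a closed condition on $c$. By (d) and Lemma \ref{lem:min}, the set $I$ contains $3\kappa(\Sigma)$ and is bounded below by $2\sqrt{\Lambda(\Sigma)}>0$. Hence $I=[c_*,\infty)$. The remaining bound on $c_*$ is in Proposition \ref{prop:necessary}.
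\end{proof}

\section{Constructing closed ancient solutions}\label{sec:closed}

We now work in $\R^{n+1}$ with $n\ge3$, and we put $m=n-1$. Points are written $(x,y)\in\R^n\times\R$, and $r=|x|$. Let $\Sigma=\{|y|=e(r)\}$ be the catenoid of neck radius $1$, where
\[
e(r)=\int_1^r\frac{d\sigma}{\sqrt{\sigma^{2m}-1}}\,.
\]
The function $e$ is concave and increases to a finite limit $b$. Let $\Omega=\{r>1,\ |y|<e(r)\}$. The Grim hyperplane that fills the slab $\{|y|<b\}$ has speed $k=\pi/(2b)$.

\begin{theorem}\label{thm:closed}
There is a smooth, closed, embedded, $O(n)\times O(1)$-invariant ancient solution $\{M_t\}_{t\le0}$ in $\overline\Omega$ with $H>0$, whose profile in the $(r,y)$-plane is a closed convex curve. In particular, $M_t$ is diffeomorphic to $S^1\times S^{n-1}$. As $t\to-\infty$, the regions bounded by $M_t$ exhaust $\Omega$.
\end{theorem}

\subsection{An exponential mode on the catenoid}

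The next lemma expresses that the rim is faster than the instability of the neck.

\begin{lemma}\label{lem:mode}
There are $\mu\in(0,k^2)$ and a smooth positive function $\psi=\psi(r)$ on $\Sigma$ such that
\[
J\psi=\mu\psi\,,\qquad|\psi|_2\le C\psi\,,\qquad(\log\psi)'\to\sqrt\mu\quad\text{as }r\to\infty\,.
\]
\end{lemma}

\begin{proof}
The substitution $\sigma^m=\sec\theta$ gives
\[
mb=\int_0^{\pi/2}(\cos\theta)^{-1/m}d\theta\le\int_0^{\pi/2}(\cos\theta)^{-1/2}d\theta=\frac{\Gamma(1/4)^2}{2\sqrt{2\pi}}<2.623\,.
\]
Hence $k^2>0.358\,m^2$. On $\Sigma$ we have $|\nabla r|^2=1-r^{-2m}$, $\Delta r=m/r$ and $|A|^2=m(m+1)r^{-2m-2}$. So, for $\varphi=\varphi(r)$,
\[
J\varphi=(1-r^{-2m})\varphi''+\frac mr\varphi'+m(m+1)r^{-2m-2}\varphi\,.
\]
We first find $\varphi>0$ and $\mu_0\in(1,k^2)$ with $J\varphi\le\mu_0\varphi$.

For $m\ge3$ take $\varphi=r^{-m}$. Then $J\varphi=mr^{-2}\varphi$, and $\mu_0=m$ is less than $0.358\,m^2$.

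For $m=2$ take $\varphi=e^{-r}r^{-13/10}$ and $\mu_0=1.4<k^2$. With $p=1/r\in(0,1]$,
\begin{gather*}
J\varphi/\varphi=1+0.6p+0.39p^2-p^4-2.6p^5+3.01p^6=1.4-(1-p)Q(p)\,,\\
Q(p)=0.4-0.2p-0.59p^2-0.59p^3+0.41p^4+3.01p^5\,.
\end{gather*}
On $[0,\frac12]$ the first four terms of $Q$ already have a positive sum. On $[\frac12,1]$ the polynomial $Q$ is convex, with $Q(\frac12)>0.19$ and $Q'(\frac12)>-0.1$. Hence $Q>0$ on $[0,1]$, as required.

Now fix $\mu\in(\mu_0,k^2)$, and let $s$ be arclength along the profile of $\Sigma$, measured from the neck. Let $\psi$ be the even solution of $J\psi=\mu\psi$ with value $1$ at $s=0$. As long as $\psi>0$,
\[
\big(r^m(\psi_s\varphi-\psi\varphi_s)\big)_s\ge(\mu-\mu_0)r^m\varphi\psi>0\,.
\]
So $\psi/\varphi$ increases for $s>0$, and $\psi$ stays positive. The function $q=\psi_s/\psi$ satisfies
\[
q_s=\mu-q^2-|A|^2-m(r_s/r)q\,,\qquad\liminf_{s\to\infty}q\ge\lim_{s\to\infty}\varphi_s/\varphi\ge-1>-\sqrt\mu\,.
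\]
Since $|A|^2$ and $r_s/r$ tend to $0$, it follows that $q\to\sqrt\mu$. In particular $q$ and $q_s$ are bounded, which gives $|\psi|_2\le C\psi$.
\end{proof}

Fix $k_0\in(\sqrt\mu,k)$ and $\gamma\in(\mu,k_0\sqrt\mu)$. Let $w$ be any positive multiple of $e^{\gamma t}\psi$. Then $w_t-Jw=(\gamma-\mu)w$, while the errors in \eqref{eq:expansion} are $O(w^2)$. Hence there is $\delta\in(0,\min\{1,b/2\})$, independent of the multiple, such that
\begin{equation}\label{eq:barrier}
\text{where }w\le\delta,\text{ the inward normal speed of }\Sigma_{w(\cdot,t)}\text{ is larger than its mean curvature.}
\end{equation}

\subsection{The approximating flows}

Put $\eps=\delta/8$, and fix $R_0\ge2$ with $e(R_0)\ge b-\eps/2$. For large $R$, consider the convex planar set $\{1\le r\le R,\ |y|\le e(r)\}$. Round off its two corners symmetrically, inside $\{r\ge R-1,\ |y|\ge b-\eps\}$, by bending the graph of $e$ downward. We can do this so that the boundary is smooth and convex, and so that the second derivative of the upper graph is at most $e''$. The hypersurface of revolution then has $H\ge0$. This follows by comparison with the catenoid where the graph increases, and from convexity elsewhere.

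Let $M^R_t$, for $t\ge0$, be its mean curvature flow, and let $K_t$ be the planar region bounded by the profile. Since $H\ge0$ is preserved, the sets $K_t$ decrease. In particular, they stay in $\{r\ge1,\ |y|\le b\}$.

Write the outward normal of the profile as $(\cos\alpha,\sin\alpha)$, and let $\lambda_1$ be its curvature. The other principal curvatures all equal $\lambda_2=\cos\alpha/r$. The equation $(\partial_t-\Delta)A=|A|^2A$ gives
\begin{align*}
(\partial_t-\Delta)\lambda_1&=|A|^2\lambda_1-2m\frac{\sin^2\alpha}{r^2}(\lambda_1-\lambda_2)\\
&=\Big(|A|^2-2n\frac{\sin^2\alpha}{r^2}\Big)\lambda_1+2\frac{\sin^2\alpha}{r^2}H\,.
\end{align*}
So $K_t$ stays convex. We write $K_t=\{|y|\le h(r,t)\}$, with $h$ concave, and we let $\ell(t)=\max_{K_t}r$ be the position of the rim. From $(\partial_t-\Delta)\sin\alpha=|A|^2\sin\alpha$ we also get
\begin{equation}\label{eq:alpha}
(\partial_t-\Delta)\alpha=\frac{m\sin\alpha\cos\alpha}{r^2}\,,\qquad(\partial_t-\Delta)y=0\,.
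\end{equation}

Next, compare the flow with the Grim hyperplanes bounding the regions
\[
\{x_1\le a-k_0t+k_0^{-1}\log\cos(k_0y)\}\,.
\]
They lie in a slab strictly wider than $\{|y|\le b\}$. With $C_0=-k_0^{-1}\log\cos(k_0b)$, the avoidance principle gives
\begin{equation}\label{eq:rim}
\ell(t)\ge\ell(t_0)+k_0(t_0-t)-C_0\qquad\text{for }t\le t_0\,.
\end{equation}

\begin{proposition}\label{prop:bootstrap}
There are constants $C_1\ge1$ and $R_1$, independent of $R$, with the following property. Let $R>R_1$. Suppose that the flow is smooth on $[0,t_0]$ and that, on this interval,
\begin{equation}\label{eq:hyp}
h(R_0,t)\ge b-\eps\,,\qquad\ell(t)\ge R_1\,.
\end{equation}
Then:
\begin{enumerate}
\item $h(r,t)\ge b-3\eps$ for $R_0\le r\le\ell(t)-C_1$ and $0\le t\le t_0$.
\item Let $r_0=\ell(t_0)-C_0-C_1-2$. Then $K_{t_0}$ contains the profile of the graph of $\delta\psi/\psi(r_0)$ over $\Sigma\cap\{r\le r_0\}$.
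\item $h(R_0,t_0)>b-\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We show that the rim stays steep. Let $k_1=\pi/(2(b-2\eps))$ and
\[
g(t)=\int_0^t\frac{mb^2}{\eps^2\ell(\tau)^2}\,d\tau\,.
\]
By \eqref{eq:rim}, we have $g(t_0)\le mb^2/(\eps^2k_0(R_1-C_0))$. This is at most $k_1\eps/2$ if $R_1$ is large.

\begin{claim}
On the outer arc $\{y\ge0,\ 0\le\alpha\le\pi/2\}$ of the profile, $\alpha\le k_1y+g(t)$.
\end{claim}

\begin{proof}[Proof of claim]
The inequality holds at $t=0$, because there $\alpha=0$ on the part of the arc with $y<b-\eps$. It also holds at both ends of the arc. At one end $\alpha=y=0$. Where $\alpha=\pi/2$, we have $y\ge b-\eps$ by \eqref{eq:hyp}.

At any point of the arc where the inequality fails, $y<b-2\eps$. Such a point has $r>R_0$, and it lies on or above the chord from $(R_0,b-\eps)$ to $(\ell,0)$. Hence $b-2\eps\ge(b-\eps)(1-r/\ell)$, which gives $r\ge\eps\ell/b$. By \eqref{eq:alpha},
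\[
(\partial_t-\Delta)(\alpha-k_1y-g)<0
\]
at that point. The claim follows from the maximum principle.
\end{proof}

On the part of the outer arc with $y\le b-3\eps$, the claim gives $\alpha\le\pi/2-k_1\eps/2$. Along the arc, $|dr/dy|=\tan\alpha$. So the point of the arc at height $b-3\eps$ has $r\ge\ell-C_1$, where $C_1=1+b\cot(k_1\eps/2)$. Now (1) follows from the concavity of $h$.

(2) Let $w=\delta e^{\gamma(t-t_0)}\psi/\psi(r_0)$ for $0\le t\le t_0$. If $R_1$ is large, then $r_0>R_0+1$, and Lemma \ref{lem:mode} has three consequences:
\begin{itemize}
\item $(\log\psi)'\ge\gamma/k_0$ for $r\ge r_0$;
\item $\psi\le\psi(r_0)$ for $r\le r_0$;
\item consequently, $\{w(\cdot,t)\le\delta\}=\{r\le r(t)\}$, where $r_0\le r(t)\le r_0+k_0(t_0-t)$.
\end{itemize}
By \eqref{eq:rim}, it follows that $r(t)\le\ell(t)-C_1-2$.

Let $\Gamma_t$ be the profile of $\Sigma_{w(\cdot,t)}$ over $\{r\le r(t)\}$. Its two endpoints are at normal distance $\delta$ from $\Sigma$, where $\Sigma$ is almost horizontal. They therefore satisfy
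\[
R_0<r<\ell(t)-C_1\,,\qquad|y|\le b-\delta/2<b-3\eps\,.
\]
By (1), they lie in the interior of $K_t$. At $t=0$ the whole arc lies in the interior of $K_0$, because $K_0$ agrees with the profile of $\overline\Omega$ for $r\le R-1$.

Suppose that $\Gamma_t$ touches $\partial K_t$ at a first time. The contact point is then interior to $\Gamma_t$. The convex set $K_t$ contains the region between the two branches of $\Gamma_t$, so the outward normals of the two curves agree there. At that point
\[
\text{inward speed of }\Sigma_w\ \le\ H_{M^R_t}\ \le\ H_{\Sigma_w}\,,
\]
which contradicts \eqref{eq:barrier}. Hence $\Gamma_{t_0}\subset K_{t_0}$.

(3) Over $\{r\le R_0+1\}$, the function $\delta\psi/\psi(r_0)$ is as small as we wish when $R_1$ is large. By (2), we get $h(R_0,t_0)\ge e(R_0)-\eps/4>b-\eps$.
\end{proof}

We enlarge $R_1$, if necessary, so that $R_1\ge R_0+C_1+2b$.

\subsection{Proof of Theorem \ref{thm:closed}}

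Let $T_R$ be the supremum of the times $t_0$ for which the hypotheses of Proposition \ref{prop:bootstrap} hold. It is positive. It is also finite, since the flow is compact.

By Proposition \ref{prop:bootstrap}(1), for $t<T_R$ the convex set $K_t$ contains the disk of radius $b/2$ centered at $(R_0+b,0)$. In polar coordinates about this center, $\partial K_t$ is a radial graph. Convexity bounds its gradient in terms of $\ell(t)$. Since $r\ge1$, the radial function solves a quasilinear equation with smooth coefficients, which is uniformly parabolic as long as $\ell$ is bounded. Standard interior estimates then bound all its derivatives. So the flow extends smoothly past $T_R$. By Proposition \ref{prop:bootstrap}(3), the first inequality in \eqref{eq:hyp} is strict at $T_R$. Therefore
\[
\ell(T_R)=R_1\,.
\]

Again by Proposition \ref{prop:bootstrap}(1), for $t\le T_R$ the hypersurface $M^R_t$ encloses a ball of radius $b/2$ whose center has $r=\ell(t)-C_1-b$ and $y=0$. Under the flow this ball survives for time $b^2/(8n)$. So $\ell$ decreases by at most $C_1+b$ during any shorter time interval. It follows that
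\begin{equation}\label{eq:upper}
\ell(t)\le R_1+C(1+T_R-t)\qquad\text{for }0\le t\le T_R\,,
\end{equation}
with $C$ independent of $R$. Taking $t=0$ shows that $T_R\to\infty$ as $R\to\infty$.

Consider the flows $M^R_{T_R+t}$ for $t\in[-T_R,0]$. On each bounded time interval, their profiles are convex and contain a fixed disk. By \eqref{eq:upper}, they also lie in a fixed compact subset of $\{r\ge1\}$. The interior estimates above are therefore uniform in $R$.

A subsequence converges smoothly to an ancient solution $\{M_t\}_{t\le0}$ in $\overline\Omega$, whose profiles are closed convex curves in $\{r\ge1\}$. It satisfies $H\ge0$. Since there are no closed minimal hypersurfaces in $\R^{n+1}$, the strong maximum principle gives $H>0$.

Finally, \eqref{eq:rim} shows that the rim of $M_t$ tends to infinity as $t\to-\infty$. Proposition \ref{prop:bootstrap}(2) passes to the limit, and it shows that the enclosed regions exhaust $\Omega$. This proves Theorem \ref{thm:closed}, and with it Theorem \ref{thmC}. \qed

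\end{document}
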